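\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\I}{\textup{I}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cl}{\textup{cl}_{\G}}
\newcommand{\val}{\textup{val}}

\title{Graph products of discrete groups and nonarchimedean surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing

\begin{abstract}
We prove that, over any local field, the class of groups admitting a discrete and faithful linear representation is closed under finite graph products. So is the class of $\mathbb Z$-linear groups. It follows that every virtually compact special group is linear over $\mathbb F_p[t]$ and embeds quasi-isometrically in some $\SL_d(k)$, for every nonarchimedean local field $k$. For closed orientable surfaces of genus at least two one can take $d=10$.

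We also show that a free product of discrete subgroups of $\SL_n(k)$ embeds discretely in dimension $n^3+n^2$. When $k$ has positive characteristic we determine the optimal dimension, which is $n$ or $n+1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a discretely valued field or $\mathbb R$, and let $\|\cdot\|$ be the operator norm associated to the $\ell_\infty$-norm on $k^n$, $n\geq 2$. A subgroup $\Gamma$ of $\SL_n(k)$ is \emph{discrete} if $\|\gamma-\I\|$ is bounded away from zero on $\Gamma\smallsetminus\{\I\}$, and \emph{metrically proper} if its bounded subsets are finite. It is \emph{quasi-isometrically embedded} if it is finitely generated and $\log\|\gamma\|\geq a|\gamma|-b$ for some $a,b>0$ and all $\gamma\in\Gamma$, where $|\gamma|$ is the word length. Each of these properties implies the one before it.

Tsouvalas \cite[Thm.~1.1 \& 3.1]{Ts} recently showed that all three properties pass to free products over a discretely valued field, at the cost of raising the dimension from $n$ to $\binom{4n^2+2n}{2n}+1$. Discreteness of free products over $\mathbb R$ is due to Danciger--Gu\'eritaud--Kassel \cite[Cor.~1.10]{DGK}. In this paper we extend both results to graph products, and we reduce the nonarchimedean dimension, optimally so in positive characteristic.

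Let $\G$ be a finite simplicial graph with a group $\Gamma_v$ at each vertex $v$. The \emph{graph product} \cite{Green} is the quotient of the free product of the $\Gamma_v$ in which $\Gamma_v$ and $\Gamma_w$ commute whenever $v$ and $w$ are adjacent. Set $\cl(x):=\sum_\sigma x^{|\sigma|}$, where $\sigma$ runs over the cliques of $\G$, including the empty one. Our bounds improve for the following rings, valued by minus the degree:
\[
A=\mathsf R[t]\ \text{ with $\mathsf R$ an integral domain},\quad\text{or}\quad A=F((t^{-1}))\ \text{ with $F$ a field}.\tag{$\dagger$}
\]
Every local field of positive characteristic is of this form.

\begin{theorem}\label{main}
Let $A$ be an unbounded subring of $k$. For each vertex $v$ of $\G$, let $\Gamma_v<\SL_n(A)$ be discrete \textup{(}resp. metrically proper, quasi-isometrically embedded\textup{)} in $\SL_n(k)$. Then the graph product of the $\Gamma_v$ embeds in $\SL_d(A)$ as a discrete \textup{(}resp. metrically proper, quasi-isometrically embedded\textup{)} subgroup of $\SL_d(k)$, where
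\[
d=n^2\,\cl(n)\ \text{ if $k$ is discretely valued},\qquad d=\cl(2n^2)\ \text{ if }k=\mathbb R.
\]
If $A$ is as in $(\dagger)$, one can take $d=\cl(n)$.
\end{theorem}

\begin{corollary}\label{closed}
The following classes are closed under finite graph products:
\begin{enumerate}
\item groups isomorphic to a discrete subgroup of some $\SL_n(k)$, for any fixed local field $k$;
\item $\mathbb Z$-linear groups;
\item $\mathsf R[t]$-linear groups, for any fixed integral domain $\mathsf R$.
\end{enumerate}
\end{corollary}

Berlai--de la Nuez \cite[Thm.~A]{BN} proved that graph products of $\mathsf R$-linear groups are linear over a polynomial ring in several variables. Part (2) answers the first half of their Question D, which goes back to Hsu--Wise \cite{HsW99}. The second half, on free products, was answered in \cite{DGK}.

For free products we can say more. Let $N(n,k)$ be the least $N$ such that the free product of any two discrete subgroups of $\SL_n(k)$ is isomorphic to a discrete subgroup of $\SL_N(k)$.

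\begin{theorem}\label{free}
Let $k$ be a discretely valued field.
\begin{enumerate}
\item If $\G$ has no edges, Theorem \ref{main} holds with $d=n^3+n^2$, and with $d=n+1$ if $A$ is as in $(\dagger)$.
\item If $k$ is a local field of positive characteristic, then $N(n,k)=n+1$ if $k$ contains an $n$-th root of unity other than $1$, and $N(n,k)=n$ otherwise.
\item For $n\geq5$ and every prime $p$, we have $N(n,\mathbb Q_p)\geq 2n-1$.
\end{enumerate}
\end{theorem}

For $n=3$ the dimension in \cite{Ts} is $5245787$, while ours is $36$ in general and $3$ or $4$ for local fields of positive characteristic. Part (1) also embeds $\SL_n(\mathsf R[t])\ast\SL_n(\mathsf R[t])$ in $\SL_{n+1}(\mathsf R[t])$; compare \cite[Cor.~1.3]{Ts}. Part (3) shows that the dimension $n+1$, familiar from abstract linearity of free products \cite{Nis,Weh,Sha}, cannot be achieved discretely over $\mathbb Q_p$. We do not determine the order of growth of $N(n,\mathbb Q_p)$.

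The same dimensions suffice for Zariski-dense groups containing a prescribed discrete group, such as a higher rank lattice. Examples of this kind, related to a problem of Nori, were given over $\mathbb R$ in \cite[Cor.~1.9]{DGK}, and over nonarchimedean local fields in \cite[Thm.~1.2]{Ts} in dimension $\binom{n^2+n}{n}+1$.

\begin{theorem}\label{nori}
Let $k$ be a nonarchimedean local field. Set $d=n^3+n^2$ if $\textup{char}\,k=0$ and $d=n+1$ otherwise. There is an injective homomorphism $\tau:\SL_n(k)\to\SL_d(k)$, given by polynomials, with the following property. For every discrete $\Gamma<\SL_n(k)$ there is a Zariski-dense discrete subgroup $\Gamma'<\SL_d(k)$ of infinite covolume such that $\Gamma'\cap\tau(\SL_n(k))=\tau(\Gamma)$ and $\Gamma'$ is the free product of $\tau(\Gamma)$ with a free group of rank $d^2$.
\end{theorem}

\subsection*{Hyperbolic groups over nonarchimedean local fields}
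Fisher--Larsen--Spatzier--Stover asked whether a closed surface group of genus at least two can act discretely and faithfully on a locally compact Euclidean building \cite[Q.~1]{FLSS}. They also left open whether it is linear over a global field of positive characteristic. More generally, the existence of a discrete hyperbolic group that is not virtually free, over any nonarchimedean local field, is recorded as open in \cite{Ts}. The closest results are the embeddings of $\mathbb Z^2\ast\mathbb Z$ in \cite{DKT}, and the quasi-isometric embeddings of doubles of free groups over the non-locally compact field $k(t)$ in \cite[Thm.~1.4]{Ts}. The next two theorems answer these three questions affirmatively.

\begin{theorem}\label{special}
Let $A$ be an unbounded subring of a discretely valued field $k$, for instance $\mathbb F_p[t]\subset\mathbb F_p((t^{-1}))$ or $\mathbb Z[\frac1p]\subset\mathbb Q_p$. Every virtually compact special group embeds in $\SL_d(A)$, for some $d$, as a quasi-isometrically embedded subgroup of $\SL_d(k)$.
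\end{theorem}

By Agol's theorem \cite{Agol}, this covers all hyperbolic groups acting properly and cocompactly on a CAT(0) cube complex. Among them are closed hyperbolic $3$-manifold groups \cite{BW}, doubles of finite-rank free groups along maximal cyclic subgroups \cite{BF,HsW10}, and groups of arbitrarily large virtual cohomological dimension \cite{JS}. For right-angled Coxeter groups the representation is explicit and computes the word length exactly.

\begin{theorem}\label{coxeter}
Let $W$ be an infinite right-angled Coxeter group whose defining graph $\G$ has $d$ nonempty cliques. There is a representation $\rho:W\to\GL_d(\mathbb Z[t])$ such that, for every discretely valued field $k$ and every $\lambda\in k$ with $|\lambda|>1$, its specialization $\rho_\lambda$ at $t=\lambda$ satisfies
\[
\|\rho_\lambda(g)\|=|\lambda|^{|g|}\qquad\forall\, g\in W.
\]
In particular, the fundamental group of any closed orientable surface of genus at least two embeds in $\SL_{10}(\mathbb F_p[t])$, and embeds quasi-isometrically in $\SL_{10}(k)$ for every nonarchimedean local field $k$.
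\end{theorem}

\section{Preliminary lemmas}

We give $k^n$, and all direct sums and tensor products of such spaces, the $\ell_\infty$-norm in the standard basis. In the nonarchimedean case $\|X\|$ is the largest absolute value of an entry of $X$. Every $\gamma\in\SL_n(k)$ has $\|\gamma\|\geq1$. As $\|\gamma\|\leq1+\|\gamma-\I\|$, for each discrete group $\Gamma$ there is $\epsilon>0$ with
\begin{equation}\label{disc}
\|\gamma-\I\|\geq\epsilon\|\gamma\|\qquad\forall\,\gamma\in\Gamma\smallsetminus\{\I\}.
\end{equation}
A \emph{shortest expression} of an element $g$ of a graph product is a factorization $g=\gamma_\ell\cdots\gamma_1$ with $\gamma_i\in\Gamma_{v_i}\smallsetminus\{1\}$ and $\ell$ minimal.

\begin{lemma}\label{criterion}
Let $\psi$ be a representation in $\SL_d(k)$ of a graph product of groups $\Gamma_v<\SL_n(k)$. Suppose there is $\kappa>0$ such that, for every shortest expression $g=\gamma_\ell\cdots\gamma_1$ with $\ell\geq1$,
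\[
\|\psi(g)-\I\|\geq\kappa\prod_{i=1}^{\ell}\big(2\|\gamma_i\|\big).
\]
Then $\psi$ is faithful with discrete image. If all $\Gamma_v$ are metrically proper \textup{(}resp. quasi-isometrically embedded\textup{)}, then so is the image.
\end{lemma}

\begin{proof}
The right-hand side is at least $2\kappa$, which gives the first claim. Since $\|\psi(g)-\I\|\leq2\|\psi(g)\|$, a bound on $\|\psi(g)\|$ bounds $\ell$ and every $\|\gamma_i\|$. This gives metric properness. If the $\Gamma_v$ are quasi-isometrically embedded, there is $a'>0$ with $\log(2\|\gamma\|)\geq\max\{\log2,a|\gamma|-b\}\geq a'|\gamma|$ on each $\Gamma_v$. Hence $\log\|\psi(g)\|\geq a'|g|+\log(\kappa/2)$.
\end{proof}

In \cite[Lem.~2.1]{Ts}, cancellation between matrix entries is prevented by raising them to a high power, which requires a large symmetric power. We separate their valuations by adjoining a root instead.

\begin{lemma}\label{root}
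Let $A$ be an unbounded subring of a discretely valued field, $k_0$ its field of fractions, and $m\geq1$. There is a valued extension $K=k_0(\theta)$ with $|\theta|>1$, $\theta^m\in A$ and
\begin{equation}\label{orth}
\Big|\sum_{j=0}^{m-1}a_j\theta^j\Big|=\max_j|a_j||\theta|^j\qquad\forall\,a_0,\dots,a_{m-1}\in k_0.
\end{equation}
Set $B:=A[\theta]$. For every $N$ there is an embedding $\iota:\SL_N(B)\to\SL_{mN}(A)$ preserving discreteness, metric properness and quasi-isometric embeddedness of subgroups. If $A$ is as in $(\dagger)$, there is instead an isomorphism $\iota:\SL_N(B)\to\SL_N(A)$ with this property.
\end{lemma}

\begin{proof}
Normalize the valuation so that $\val(k_0^\ast)=\mathbb Z$. Choose $a,b,z\in A$ with $\val(a/b)=1$ and $|z|>1$. For large $j$, the element $\pi:=ab^{m-1}z^{mj}\in A$ has negative valuation congruent to $1$ modulo $m$. Let $\theta^m=\pi$ and extend the valuation to $k_0(\theta)$. The valuations of $1,\theta,\dots,\theta^{m-1}$ are distinct modulo $\mathbb Z$, which proves (\ref{orth}).

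These powers therefore form a basis of $B$ over $A$. Let $\iota$ be restriction of scalars in this basis. By (\ref{orth}), it changes $\|g\|$ and $\|g-\I\|$ by bounded factors. If $A$ is as in $(\dagger)$, take $\pi=t$. Then $\theta\mapsto t$ defines an isomorphism $B\to A$ which raises absolute values to the power $m$, and we apply it to each entry.
\end{proof}

\begin{lemma}\label{forms}
In the notation above, index coordinates by $0,\dots,n-1$ and let $u:=(1,\theta,\dots,\theta^{n-1})^{\textup t}$.
\begin{enumerate}
\item If $m\geq n^2$, the linear form $f(x):=\sum_i\theta^{ni}x_i$ satisfies $|f(Xu)|\geq\|X\|$ for every $n\times n$ matrix $X$ over $k_0$.
\item If $m\geq2n^2$, the linear form $f'(x):=\sum_{i\geq1}\theta^{2ni}(x_i-\theta^ix_0)$ satisfies $f'(u)=0$ and $|f'(Xu)|\geq\|X-X_{00}\I\|$ for every such $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply (\ref{orth}) to $f(Xu)=\sum_{i,j}X_{ij}\theta^{ni+j}$.

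For (2), clearly $f'(u)=0$, so we may subtract a scalar matrix and assume $X_{00}=0$. Let $p_i:=\sum_jX_{ij}\theta^j$. Each $p_i-\theta^ip_0$ has degree less than $2n$ in $\theta$. By (\ref{orth}), all of its coefficients have absolute value at most $|f'(Xu)|$. For $j\geq1$, the coefficient of $\theta^{n-1+j}$ in $p_{n-1}-\theta^{n-1}p_0$ is $-X_{0j}$. Thus the same bound holds for the coefficients of $p_0$, and then for those of every $p_i$.
\end{proof}

The last lemma is needed only over $\mathbb R$. It is a standard estimate for polymer models \cite{KP,Dob}, and we recall its inductive proof.

\begin{lemma}\label{polymer}
Let $\mathcal H$ be a finite graph with $\ell$ vertices, all of degree at most $\Delta$, where $\Delta\geq2$. Let $\omega$ be a real function on sets of vertices such that $\omega(\varnothing)=1$ and $\omega(R\cup R')=\omega(R)\omega(R')$ whenever $R,R'$ are disjoint and not joined by an edge. If $|\omega(R)|\leq(3\Delta^22^{\Delta+1})^{-|R|}$ for all $R$, then $|\sum_R\omega(R)|\geq2^{-\ell}$.
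\end{lemma}

\begin{proof}
Write $Z(\Lambda):=\sum_{R\subset\Lambda}\omega(R)$. We show by induction on $|\Lambda|$ that $|Z(\Lambda)|\geq\frac12|Z(\Lambda\smallsetminus\{x\})|$ for every $x\in\Lambda$. Sorting subsets by the component containing $x$ gives
\[
Z(\Lambda)-Z(\Lambda\smallsetminus\{x\})=\sum_{x\in R\subset\Lambda,\ R\text{ connected}}\omega(R)\,Z(\Lambda\smallsetminus R^+),
\]
where $R^+$ consists of $R$ and its neighbors. By induction, $|Z(\Lambda\smallsetminus R^+)|\leq2^{(\Delta+1)|R|}|Z(\Lambda\smallsetminus\{x\})|$. At most $\Delta^{2s}$ connected sets of size $s$ contain $x$, since each is traced out by a walk of length $2s-2$ starting at $x$. So the sum has absolute value at most $\sum_{s\geq1}3^{-s}|Z(\Lambda\smallsetminus\{x\})|=\frac12|Z(\Lambda\smallsetminus\{x\})|$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{graph}

\subsection{A representation indexed by cliques}
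The construction is guided by the normal form in a graph product \cite{Green}, where the syllables that can be moved to the left end of a word span a clique. Applying an element of $\Gamma_v$ should add $v$ to this clique and erase the vertices not adjacent to $v$.

Let $B$ be a commutative ring. For each vertex $v$, suppose we are given an action of $\Gamma_v$ on $U_v=B^N$, a linear form $f_v$ on $U_v$, and a cocycle $c_v:\Gamma_v\to U_v$. The last condition means $c_v(\gamma\gamma')=c_v(\gamma)+\gamma c_v(\gamma')$.

Set $E_v:=Be\oplus U_v$. Extend the action by $\gamma e=e$, and extend $f_v$ by $f_v(e)=1$. Let $e^\ast$ be the form on $E_v$ with $e^\ast(e)=1$ and $e^\ast(U_v)=0$. For a vector $a$ and a form $b$, write $a\otimes b$ for the operator $x\mapsto b(x)a$. For $\gamma\in\Gamma_v$, define two operators on $\bigotimes_wE_w$ as tensor products, according to the following table:
\[
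\begin{array}{c|ccc}
 & \text{on }E_v & \text{on }E_w,\ w\text{ adjacent to }v & \text{on every other }E_w\\ \hline
D(\gamma) & \gamma & \I & \I\\
T(\gamma) & c_v(\gamma)\otimes e^\ast & \I & e\otimes f_w
\end{array}
\]
For a clique $\sigma$, let $U_\sigma$ be the tensor product of the $U_v$ for $v\in\sigma$ and of the lines $Be$ for $v\notin\sigma$. The module $V:=\bigoplus_\sigma U_\sigma$ is free of rank $\cl(N)$.

\begin{lemma}\label{rep}
The formula $\rho(\gamma):=D(\gamma)+T(\gamma)$ defines a representation of the graph product on $V$. For $\gamma\in\Gamma_v$, the determinant of $\rho(\gamma)$ on $V$ is a power of the determinant of $\gamma$ on $U_v$.
\end{lemma}

\begin{proof}
Let $\gamma,\gamma'\in\Gamma_v$. Then $T(\gamma)T(\gamma')=0$ because $e^\ast(U_v)=0$. The cocycle identity and $e^\ast\circ\gamma'=e^\ast$ give $D(\gamma)T(\gamma')+T(\gamma)D(\gamma')=T(\gamma\gamma')$. Also $T(1)=0$. Thus $\rho$ is a homomorphism on $\Gamma_v$.

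Now let $v,v'$ be adjacent. The operators attached to $v$ act trivially on $E_{v'}$, and vice versa. On any third factor $E_w$, each of them acts by $\I$ or by $e\otimes f_w$. Hence $\rho(\Gamma_v)$ and $\rho(\Gamma_{v'})$ commute.

Finally, $D(\gamma)$ preserves every $U_\sigma$. The operator $T(\gamma)$ vanishes on $U_\sigma$ if $v\in\sigma$. Otherwise it maps $U_\sigma$ to $U_{v\cdot\sigma}$, where
\[
v\cdot\sigma:=\{v\}\cup\{w\in\sigma:w\text{ is adjacent to }v\}
\]
is again a clique. So $V$ is invariant, and $\rho(\gamma)$ is block triangular on $V$ with the same diagonal blocks as $D(\gamma)$.
\end{proof}

\subsection{The main estimate}
Assume that $B$ lies in a field $L$ which is discretely valued or equal to $\mathbb R$. Let $r$ be the number of vertices of $\G$. Set $\mathbf e:=\bigotimes_ve\in V$ and $\mathbf f:=\bigotimes_vf_v$, and put $\delta(\gamma):=f_v(c_v(\gamma))$ for $\gamma\in\Gamma_v$.

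\begin{proposition}\label{estimate}
Suppose that $C\geq1$ and $\eta>0$ satisfy, for all $v$ and all $\gamma\in\Gamma_v\smallsetminus\{1\}$,
\[
\|f_v\|\leq C,\qquad\|c_v(\gamma)\|\leq C|\delta(\gamma)|,\qquad\|\gamma\|\leq\eta|\delta(\gamma)|,
\]
with norms taken on $E_v$. Let $g=\gamma_\ell\cdots\gamma_1$ be a shortest expression.
\begin{enumerate}
\item If $L$ is discretely valued and $C^{2r}\eta<1$, then $|\mathbf f(\rho(g)\mathbf e)|=\prod_i|\delta(\gamma_i)|$.
\item If $L=\mathbb R$ and $C^{2r}\eta\leq(12r^22^{2r+1})^{-1}$, then $|\mathbf f(\rho(g)\mathbf e)|\geq2^{-\ell}\prod_i|\delta(\gamma_i)|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\gamma_j\in\Gamma_{v_j}$. For each vertex $v$, let $I_v$ be the set of $j\in\{1,\dots,\ell\}$ such that $v_j$ is not adjacent to $v$; this includes the case $v_j=v$. If $i<j$ are consecutive in $I_v$, we cannot have $v_i=v_j=v$. Indeed, the syllables between them would commute with $\Gamma_v$, and merging $\gamma_i$ with $\gamma_j$ would shorten the expression.

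Expand the product of the operators $D(\gamma_j)+T(\gamma_j)$, and index each term by the set $R$ of positions at which $D$ is chosen. Each term is a tensor product of operators, so
\[
\mathbf f(\rho(g)\mathbf e)=\sum_{R\subset\{1,\dots,\ell\}}\ \prod_v\Phi_v(R),\qquad\Phi_v(R):=f_v(Y_\ell\cdots Y_1e),
\]
where $Y_j$ is the action on $E_v$ of the operator chosen at position $j$. Explicitly, $Y_j=\I$ for $j\notin I_v$. For $j\in I_v\cap R$, we have $Y_j=\gamma_j$ if $v_j=v$ and $Y_j=\I$ otherwise. For $j\in I_v\smallsetminus R$, the operator $Y_j=a_j\otimes b_j$ has rank one, with
\[
(a_j,b_j)=\begin{cases}(c_v(\gamma_j),e^\ast)&\text{if }v_j=v,\\(e,f_v)&\text{otherwise.}\end{cases}
\]
Put also $a_0:=e$, $b_{\ell+1}:=f_v$ and $\overline I_v:=I_v\cup\{0,\ell+1\}$. If $i<j$ are consecutive in $\overline I_v$, then $a_i=e$ or $b_j=f_v$, by the first paragraph. In both cases $b_j(a_i)=f_v(a_i)$, and this number is $\delta(\gamma_i)$ if $v_i=v$ and $1$ otherwise. In particular,
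\[
\Phi_v(\varnothing)=\prod_{i:\,v_i=v}\delta(\gamma_i)\neq0.
\]

A \emph{$v$-run} of $R$ is a maximal nonempty set $J\subset R\cap I_v$ of elements that are consecutive in $I_v$. Let $i$ and $j$ be the elements of $\overline I_v$ just before and just after $J$, and let $Y_J$ be the ordered product of the $Y_h$ for $h\in J$. The rank-one operators cut $\Phi_v(R)$ into scalar factors, and we obtain
\[
\frac{\Phi_v(R)}{\Phi_v(\varnothing)}=\prod_{J\text{ a $v$-run of }R}\omega_v(J),\qquad\omega_v(J):=\frac{b_j(Y_Ja_i)}{f_v(a_i)\prod_{h\in J,\,v_h=v}\delta(\gamma_h)}.
\]
The number $\omega_v(J)$ depends on $J$ but not otherwise on $R$. Since $\|b_j\|\leq C$ and $\|a_i\|\leq C|f_v(a_i)|$, we have
\[
|\omega_v(J)|\leq C^2\eta^{\#\{h\in J:\,v_h=v\}}.
\]
Let $\omega(R)$ be the product of the $\omega_v(J)$ over all vertices $v$ and all $v$-runs $J$ of $R$. There are at most $r|R|$ such pairs $(v,J)$, and each $h\in R$ lies in exactly one $v_h$-run. Therefore
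\begin{equation}\label{expansion}
\mathbf f(\rho(g)\mathbf e)=\Big(\sum_R\omega(R)\Big)\prod_{i=1}^{\ell}\delta(\gamma_i),\qquad\omega(\varnothing)=1,\qquad|\omega(R)|\leq(C^{2r}\eta)^{|R|}.
\end{equation}
Part (1) now follows from the ultrametric inequality.

For (2), let $\mathcal H$ be the graph on $\{1,\dots,\ell\}$ joining two indices when they are consecutive in some $I_v$. Its degrees are at most $2r$. If $R,R'$ are disjoint and not joined by an edge, then the $v$-runs of $R\cup R'$ are those of $R$ together with those of $R'$. Hence $\omega(R\cup R')=\omega(R)\omega(R')$, and Lemma \ref{polymer} applies with $\Delta=2r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first realize the $\Gamma_v$ in a group $\SL_N(B)$ so that, for some $u\in B^N$, some linear form $f$ on $B^N$ and some $\epsilon>0$,
\begin{equation}\label{detect}
|f(\gamma u-u)|\geq\epsilon\|\gamma\|\qquad\forall\,v,\ \forall\,\gamma\in\Gamma_v\smallsetminus\{\I\}.
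\end{equation}
This is the hypothesis used for free products in \cite[Prop.~2.3]{Ts}.

If $k$ is discretely valued, take $N=n$, and take $B$ and $L=K$ from Lemma \ref{root} with $m=n^2$. Then (\ref{detect}) follows from (\ref{disc}) and Lemma \ref{forms}(1), applied to $X=\gamma-\I$.

If $k=\mathbb R$, take $B=A$, $L=\mathbb R$ and $N=2n^2$. As in \cite{DGK}, we use quadratic forms. Let $\gamma\in\SL_n(A)$ act on pairs of $n\times n$ matrices by $(X,Y)\mapsto(\gamma X\gamma^{\textup t},\gamma Y)$. This action is faithful, has determinant $1$, and has norm $\|\gamma\|^2$, so it preserves our three properties. For $u=(\I,\I)$ and $f(X,Y)=\operatorname{tr}X-2\operatorname{tr}Y$ we get
\[
f(\gamma u-u)=\sum_{i,j}(\gamma-\I)_{ij}^2\geq\tfrac1n\|\gamma-\I\|^2.
\]
By (\ref{disc}), this gives (\ref{detect}) for the new action.

Now fix $\lambda\in A$, and set $U_v:=B^N$, $f_v:=f$ and $c_v(\gamma):=\lambda(\gamma u-u)$. For $\gamma\neq\I$ we have
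\[
|\delta(\gamma)|\geq\epsilon|\lambda|\,\|\gamma\|,\qquad\|c_v(\gamma)\|\leq2|\lambda|\,\|u\|\,\|\gamma\|\leq2\epsilon^{-1}\|u\|\,|\delta(\gamma)|.
\]
So the hypotheses of Proposition \ref{estimate} hold with $C$ independent of $\lambda$ and $\eta=(\epsilon|\lambda|)^{-1}$. Since $A$ is unbounded, we can choose $\lambda$ so that the proposition applies and $\eta\leq\frac14$. Then, for a shortest expression with $\ell\geq1$,
\[
|\mathbf f(\rho(g)\mathbf e)|\geq\prod_i\big(2\|\gamma_i\|\big)\geq2.
\]
As $\mathbf f(\mathbf e)=1$, it follows that $\|\rho(g)-\I\|\geq(2\|\mathbf f\|)^{-1}\prod_i(2\|\gamma_i\|)$. By Lemmas \ref{rep} and \ref{criterion}, $\rho$ embeds the graph product in $\SL_{\cl(N)}(B)$ with the required properties. When $k$ is discretely valued, we finish by composing with the map $\iota$ of Lemma \ref{root}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closed}]
Adding diagonal blocks, we may assume that all vertex groups lie in the same special linear group. For (1) take $A=k$, using $\SL_n(\mathbb C)<\SL_{2n}(\mathbb R)$ when $k=\mathbb C$. For (2) and (3) take $A=\mathbb Z$ and $A=\mathsf R[t]$. In these two rings nonzero elements have absolute value at least $1$, so $\SL_n(A)$ is discrete.
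\end{proof}

\section{Free products in small dimension}

We conjugate the free factors by large unipotent matrices. This is a valued version of the conjugation by matrices with transcendental entries in \cite{Nis,Weh,Sha}.

Let $L$ be discretely valued, and let $P\neq0$ be an $N\times N$ matrix over $L$ with $P^2=0$. Put $w(\mu):=\I+\mu P\in\SL_N(L)$, so that $w(\mu)w(\mu')=w(\mu+\mu')$. For $0<\epsilon\leq1$, call $\gamma\in\SL_N(L)$ \emph{$\epsilon$-transverse} if
\[
\|P\gamma x\|\geq\epsilon\|P\|\,\|\gamma\|\,\|x\|\qquad\forall\,x\in\operatorname{im}P.
\]

\begin{lemma}\label{pingpong}
Let $\gamma_1,\dots,\gamma_\ell$ be $\epsilon$-transverse, let $|\mu_i|\,\|P\|\geq2\epsilon^{-2}$ for all $i$, and let $0\neq x\in\operatorname{im}P$. Then $y:=\gamma_\ell w(\mu_{\ell-1})\cdots\gamma_2w(\mu_1)\gamma_1x$ satisfies
\[
\|Py\|\geq\tfrac\epsilon2\|P\|\,\|x\|\prod_i\big(2\|\gamma_i\|\big),\qquad\|w(\mu_\ell)y\|\geq\|x\|\prod_i\big(2\|\gamma_i\|\big).
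\]
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the set of vectors $z=x'+x''$ with $x'\in\operatorname{im}P$ and $\|x''\|<\epsilon\|x'\|$. For such $z$ we have $\|z\|=\|x'\|$ and $\|P\gamma_ix''\|<\|P\gamma_ix'\|$. Hence $\|P\gamma_iz\|\geq\epsilon\|P\|\,\|\gamma_i\|\,\|z\|$, and so $\|\mu_iP\gamma_iz\|\geq2\epsilon^{-1}\|\gamma_i\|\,\|z\|$. Thus $w(\mu_i)\gamma_iz=\mu_iP\gamma_iz+\gamma_iz$ lies in $\mathcal C$ and has norm at least $2\|\gamma_i\|\,\|z\|$. Both estimates follow by induction, starting from $x\in\mathcal C$.
\end{proof}

\begin{proposition}\label{combine}
Let $\Gamma_0,\dots,\Gamma_s<\SL_N(L)$ be groups whose nontrivial elements are $\epsilon$-transverse. Let $|\lambda|>\max\{1,2\epsilon^{-2}\|P\|^{-1}\}$, and set $\lambda_0:=0$ and $\lambda_j:=\lambda^j$ for $j\geq1$. Then the representation $\psi$ of $\Gamma_0\ast\cdots\ast\Gamma_s$ given on $\Gamma_j$ by $\psi(\gamma)=w(\lambda_j)\gamma w(-\lambda_j)$ satisfies the hypothesis of Lemma \ref{criterion}.
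\end{proposition}

\begin{proof}
Let $g=\gamma_\ell\cdots\gamma_1$ be reduced, with $\gamma_i\in\Gamma_{j_i}$, and let $0\neq x\in\operatorname{im}P$. Every $w(\mu)$ fixes $x$. Hence $\psi(g)x=w(\lambda_{j_\ell})y$, where $y$ is as in Lemma \ref{pingpong} with $\mu_i=\lambda_{j_i}-\lambda_{j_{i+1}}$; note that $|\mu_i|\geq|\lambda|$. Since $Pw(\mu)=P$ and $Px=0$, we get $P(\psi(g)-\I)x=Py$. The first estimate of Lemma \ref{pingpong} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}(1)]
Take $m\geq n^2$ and $u,f$ as in Lemma \ref{forms}(1). On $K\oplus K^n$ define
\[
\hat u:=(1,u),\qquad\hat f(x_0,x):=f(x)-f(u)x_0,\qquad P:=\hat u\otimes\hat f.
\]
Then $P$ has entries in $B$, and $P^2=0$. For $h\in\SL_n(k_0)$, write $\hat h:=\textup{diag}(1,h)$. We have
\begin{equation}\label{hat}
\|P\hat h\hat u\|=|f(hu-u)|\,\|\hat u\|\geq\|h-\I\|\,\|\hat u\|.
\end{equation}
By (\ref{disc}), there is $\epsilon>0$ such that $\hat\gamma$ is $\epsilon$-transverse for every nontrivial element $\gamma$ of every factor. Proposition \ref{combine}, with $\lambda\in A$, embeds the free product in $\SL_{n+1}(B)$. Now take $m=n^2$ and compose with $\iota$.
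\end{proof}

\begin{proof}[Proof of Theorem \ref{free}(2)]
\emph{Upper bounds.} Part (1) gives $N(n,k)\leq n+1$. Suppose that $1$ is the only $n$-th root of unity in $k$, so that $\SL_n(k)$ has no nontrivial scalar matrices. Take $A=k$, $m=2n^2$ and $P:=u\otimes f'$, as in Lemma \ref{forms}(2).

Let $\Gamma<\SL_n(k)$ be discrete and $\gamma\in\Gamma$. If $\|\gamma-a\I\|<\|\gamma\|$ for some $a\in k$, then $|a|=\|\gamma\|$ and $1=|\det\gamma|=|a|^n$. So $\|\gamma-a\I\|\geq\|\gamma\|$ for all $a$ whenever $\|\gamma\|>1$. As $k$ is local, only finitely many nontrivial elements of $\Gamma$ have norm $1$, and none of them is scalar. By Lemma \ref{forms}(2), all nontrivial elements of $\Gamma$ are therefore $\epsilon$-transverse for a common $\epsilon$. Proposition \ref{combine} and the isomorphism $\iota$ give $N(n,k)\leq n$.

\emph{Lower bounds.} Let $\pi$ be a uniformizer, and let $\Lambda\simeq\mathbb Z^{n-1}$ be the group of diagonal matrices in $\SL_n(k)$ whose diagonal entries are powers of $\pi$. Let $c\in\SL_n(k)$ be a signed permutation matrix of an $n$-cycle, and let $\zeta\in k$ satisfy $\zeta^n=1$. The group $\Gamma:=\langle\Lambda,c,\zeta\I\rangle$ is discrete. Let $\psi:\Gamma\ast\Gamma\to\SL_N(k)$ be discrete and faithful, and restrict it to the first factor.

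Triangularize $\psi(\Lambda)$ over a finite extension of $k$. The valuations of the diagonal characters are elements $\nu_1,\dots,\nu_N$ of $\textup{Hom}(\Lambda,\mathbb Q)$ with sum zero. If $\gamma\in\Lambda$ is killed by all $\nu_i$, then $\psi(\gamma)$ has bounded powers, so $\gamma$ is trivial. Thus the $\nu_i$ span a space of dimension $n-1$, and $N\geq n$.

Suppose $N=n$. Then $\sum\nu_i=0$ is, up to scaling, the only linear relation among the $\nu_i$. In particular they are distinct, so $\psi(\Lambda)$ has exactly $n$ common eigenlines, and $\psi(c)$ permutes them. The element $c$ fixes no nonzero vector of $\textup{Hom}(\Lambda,\mathbb Q)$, so the $\nu_i$ in any orbit add up to zero. Hence there is only one orbit. Since $\psi(\zeta\I)$ commutes with $\psi(\Lambda)$ and $\psi(c)$, it is scalar. But $\Gamma\ast\Gamma$ has trivial center, so $\zeta=1$. Consequently $N\geq n+1$ if we can choose $\zeta\neq1$.
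\end{proof}

\begin{proof}[Proof of Theorem \ref{free}(3)]
Let $\mathbf G$ be the special unitary group of the standard Hermitian form in $n$ variables over an imaginary quadratic field in which $p$ splits. Then $\Gamma:=\mathbf G(\mathbb Z[\frac1p])$ is a cocompact lattice in $\mathbf G(\mathbb Q_p)\simeq\SL_n(\mathbb Q_p)$. By Margulis superrigidity \cite[Ch.~VIII, Thm.~B]{Mar}, every finite-dimensional representation of $\Gamma$ over $\mathbb Q_p$ agrees on a finite-index subgroup with an algebraic representation of $\SL_n(\mathbb Q_p)$.

Suppose that $\psi:\Gamma\ast\Gamma\to\SL_N(\mathbb Q_p)$ is discrete and faithful, with $N\leq2n-2$. Let $\tau_1,\tau_2$ be the algebraic representations obtained from the two factors; both are nontrivial. For $n\geq5$, every nontrivial irreducible representation of $\SL_n$ other than the standard one and its dual has dimension at least $\binom n2\geq2n$. So there are splittings $\mathbb Q_p^N=E_i\oplus F_i$, with $\dim E_i=n$, such that the image of $\tau_i$ is $\SL(E_i)\times\{\I_{F_i}\}$.

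Choose $0\neq x\in E_1\cap E_2$. As $2(N-n)+1<N$, some nonzero linear form $\phi$ vanishes on $F_1$, $F_2$ and $x$. The unbounded sequence $u_j:=\I+p^{-j}x\otimes\phi$ lies in the images of both $\tau_1$ and $\tau_2$. By cocompactness, there are elements $\gamma_{ij}$ of the $i$-th factor such that $\psi(\gamma_{ij})^{-1}u_j$ stays bounded. The elements $\gamma_{1j}^{-1}\gamma_{2j}$ then form an infinite subset of $\Gamma\ast\Gamma$ with bounded image, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nori}]
Apply Lemma \ref{root} with $A=k$, and set $\tau(h):=\iota(\hat h)$. In characteristic zero take $m=n^2$, so that $\tau$ is a sum of standard and trivial representations. If $k=\mathbb F_q((t^{-1}))$, take $m\geq n^2$ to be a power of $q$, so that $\tau(h)=\textup{diag}(1,(h_{ij}^m))$. In both cases $\|\tau(h)\|$ is a fixed positive power of $\|h\|$. Transport the matrix $P$ of (\ref{hat}) to $k^d$ in the same way.

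Choose $0<\epsilon_0\leq1$ such that $\Sigma:=\{h\in\SL_n(k):\|h-\I\|\geq\epsilon_0\}$ contains $\Gamma\smallsetminus\{\I\}$. Note that $\Sigma$ contains every element of norm greater than $1$. By (\ref{hat}), all elements of $\tau(\Sigma)$ are $\epsilon$-transverse for some $\epsilon>0$. Let $\Omega:=\{h\in\SL_d(k):\|h-\I\|<\epsilon\}$. For $h\in\Omega$ and $\gamma\in\SL_d(k)$ we have $\|h\gamma h^{-1}-\gamma\|<\epsilon\|\gamma\|$, so conjugation by $h$ preserves $\epsilon$-transversality.

Let $a:=\tau(\textup{diag}(\pi,\pi^{-1},1,\dots,1))$, with $\pi$ a uniformizer. For any $h_1,\dots,h_{d^2}\in\Omega$, Proposition \ref{combine} applies to $\Gamma_0:=\tau(\Gamma)$ and $\Gamma_j:=h_j\langle a\rangle h_j^{-1}$, with $\lambda$ independent of the $h_j$. The image $\Gamma'$ of $\psi$ is discrete and has the stated free product decomposition. It surjects onto $\mathbb Z$, so it is not a lattice, by property (T).

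We choose the $h_j$ inductively to make $\Gamma'$ Zariski-dense. The Zariski closure $S$ of $\langle a\rangle$ is a one-dimensional torus, and its conjugates generate $\SL_d$. Let $H_j$ be the Zariski closure of $\psi(\Gamma_0\ast\cdots\ast\Gamma_j)$. If $H_{j-1}\neq\SL_d$, then $\{g:gSg^{-1}\subset H_{j-1}\}$ is a proper closed subvariety. It cannot contain the open set $w(\lambda_j)\Omega$, so we can choose $h_j$ with $\dim H_j>\dim H_{j-1}$. Hence $H_{d^2}=\SL_d$.

Finally, suppose $\psi(g)=\tau(h)$ with $g\notin\Gamma_0$. Multiplying by elements of $\Gamma_0$, we may assume that the first and last syllables of $g$ are not in $\Gamma_0$. Let $0\neq x\in\operatorname{im}P$. The second estimate of Lemma \ref{pingpong} gives $\|\psi(g^{-1})x\|\geq2\|x\|$. Thus $\|h^{-1}\|>1$, and $\tau(h^{-1})$ is $\epsilon$-transverse. The first estimate then applies to $y=\tau(h^{-1})\psi(g)x=x$ and gives $Px\neq0$. This contradicts $P^2=0$.
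\end{proof}

\section{Right-angled Coxeter groups and special groups}

\begin{proof}[Proof of Theorem \ref{coxeter}]
The group $W$ is the graph product of the groups $\{1,s_v\}$ of order two. In \S\ref{graph} take $B=U_v=\mathbb Z[t]$ and $f_v=\textup{id}$, let $s_v$ act by $-1$, and set $c_v(s_v):=t$. Then $V$ has a basis $(e_\sigma)$ indexed by the cliques, and Lemma \ref{rep} gives the representation
\begin{equation}\label{explicit}
\rho(s_v)e_\sigma=\begin{cases}-e_\sigma&\text{if }v\in\sigma,\\e_\sigma+t\,e_{v\cdot\sigma}&\text{if }v\notin\sigma.\end{cases}
\end{equation}
These matrices have the shape of those attached to a $W$-graph by Kazhdan--Lusztig \cite{KL}.

Specialize $t$ to $\lambda$. Since $\|\rho_\lambda(s_v)\|=|\lambda|$, we have $\|\rho_\lambda(g)\|\leq|\lambda|^{|g|}$. Proposition \ref{estimate}(1), with $C=1$ and $\eta=|\lambda|^{-1}$, shows that $\|\rho_\lambda(g)e_\varnothing\|=|\lambda|^{|g|}$.

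The nonempty cliques span an invariant submodule of rank $d$. Since $W$ is infinite, for each $g\in W$ there is a vertex $v$ with $|gs_v|=|g|+1$. The identity
\[
\rho_\lambda(gs_v)e_\varnothing=\rho_\lambda(g)e_\varnothing+\lambda\rho_\lambda(g)e_{\{v\}}
\]
then forces $\|\rho_\lambda(g)e_{\{v\}}\|=|\lambda|^{|g|}$. So the restriction of $\rho$ to this submodule is the required representation. Each $\rho_\lambda$ is faithful, because only the identity has norm $1$.

Now let $\G$ be a pentagon. Then $d=10$, and $W$ is the reflection group of a right-angled hyperbolic pentagon, of Euler characteristic $-\frac14$. Send the generators to nonzero elements of $(\mathbb Z/2)^2$ so that adjacent ones have different images. The kernel is torsion-free of index $4$, so it is the group of a closed surface of Euler characteristic $-1$. Its elements of even length form the group of the orientable surface of genus two, which contains the orientable surface groups of all higher genera with finite index. These groups are undistorted in $W$. They map into $\SL_{10}$ because $\det\rho(s_v)=-1$ for all $v$. Taking $\lambda=t\in\mathbb F_p((t^{-1}))$ gives the embedding in $\SL_{10}(\mathbb F_p[t])$.
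\end{proof}

\begin{proof}[Proof of Theorem \ref{special}]
Fix $\lambda\in A$ with $|\lambda|>1$. The matrix $\left(\begin{smallmatrix}\lambda&-1\\1&0\end{smallmatrix}\right)$ has an eigenvalue of absolute value $|\lambda|$, so it generates a quasi-isometrically embedded copy of $\mathbb Z$ in $\SL_2(A)$. By Theorem \ref{main}, the statement holds for finitely generated right-angled Artin groups.

Let $\Gamma$ be virtually compact special. By Haglund--Wise \cite{HaW}, some finite-index subgroup $\Lambda$ of $\Gamma$ is the fundamental group of a compact cube complex admitting a local isometry to the Salvetti complex of such an Artin group. This map lifts to an isometric embedding of universal covers, so $\Lambda$ is an undistorted subgroup of the Artin group. The statement therefore holds for $\Lambda$.

Induce the resulting representation from $\Lambda$ to $\Gamma$. The induced representation is faithful, is defined over $A$, and has determinant $\pm1$. Its restriction to $\Lambda$ contains the original one as a diagonal block, so the logarithm of its norm grows at least linearly in the word length of $\Gamma$. Adding the determinant as one more diagonal block completes the proof.
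\end{proof}

\begin{remarks}
(1) For a double of a free group, the dimension given by Theorem \ref{special} depends on the double. Over the larger field $k(t)$ with the Gauss valuation, \cite[Thm.~1.4]{Ts} gives a uniform dimension. We do not know whether a uniform dimension exists over $k$.

(2) The second half of \cite[Q.~1]{FLSS} asks whether the building can be a finite product of trees of bounded valence; see also \cite{Button}. Our results do not answer this. Nor do we know the least $d$ for which $\SL_d(k)$ contains a discrete surface group of genus two, when $k$ is a nonarchimedean local field. By Theorem \ref{coxeter} it is at most $10$.

(3) Theorem \ref{free} leaves the gap $2n-1\leq N(n,\mathbb Q_p)\leq n^3+n^2$ for $n\geq5$. Its proof shows that dimension $n+1$ always suffices after passing to a field extension of degree $n^2$.
\end{remarks}

\end{document}
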